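\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{rem}[prop]{Remark}
\def\C{\mathbb C}
\def\G{\mathcal G}
\def\A{\mathcal A}
\def\om{\omega}
\def\ep{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator*{\osc}{osc}

\title[Scalar-flat resolutions of quotient singularities]
{Complete scalar-flat K\"ahler metrics on resolutions\\ of non-isolated quotient singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that for every finite group $\Gamma\subset U(n)$ without complex reflections, $\C^n/\Gamma$ has a resolution carrying a complete scalar-flat K\"ahler metric of bounded geometry, which approaches the flat metric at a quadratic rate away from the singular set. No assumption is made on the singular set, so the exceptional divisor is in general noncompact. The metric is a limit of solutions to a modified system for the potential and its determinant. The proof rests on one-sided determinant estimates which are uniform in the modification, and on a large scale estimate for the Green operator of the unknown metric.
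\end{abstract}

\maketitle

\section{Introduction}

Let $\Gamma\subset U(n)$, $n\ge2$, be a nontrivial finite group without complex reflections, and let $Y=\C^n/\Gamma$. The points with nontrivial stabilizer form a union $\Sigma$ of linear subspaces of codimension at least two, and $\Sigma/\Gamma$ is the singular set of $Y$. We write
$$dd^c=\sqrt{-1}\partial\bar\partial,\qquad \beta=dd^c|z|^2,\qquad \rho=\dist(\cdot,\Sigma).$$
The problem is to find a resolution $\pi:X\to Y$ and a complete K\"ahler metric $\om$ on $X$, asymptotic to $\beta$, with zero scalar curvature. If $\om=\om_0+dd^c\psi$ for a reference metric $\om_0$, this is a fourth order equation for $\psi$, equivalent to the system
\begin{equation}\label{sys}
\om^n=e^F\om_0^n,\qquad \Delta_\om F=\tr_\om\Ric(\om_0),
\end{equation}
where $\Delta_\om=\tr_\om dd^c$. For a torus invariant metric, \eqref{sys} is the Legendre transform of Abreu's equation \cite{Ab}.

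We prove the following theorem.

\begin{theo}\label{main}
For every such $\Gamma$ there are a projective resolution $\pi:X\to\C^n/\Gamma$, which is an isomorphism over the smooth locus, and a complete scalar-flat K\"ahler metric $\om$ on $X$ of bounded geometry, such that
\begin{equation}\label{decay}
|\nabla^k(\om-\beta)|_\beta\le C_k\,\rho^{-2-k}\quad\text{on }\{\rho\ge1\},\qquad k=0,1,2,\dots
\end{equation}
\end{theo}

By the Chevalley--Shephard--Todd theorem, any quotient of $\C^n$ by a finite linear group is isomorphic to a quotient by a group without reflections. Hence all these varieties have complete scalar-flat resolutions. The symmetric products of $\C^m$, $m\ge3$, are examples with non-isolated singularities and no crepant resolution.

The problem comes from the desingularization of K\"ahler orbifolds of constant scalar curvature, where such spaces are the local models \cite{AP}. In dimension two it was solved by Kronheimer, LeBrun, Calderbank--Singer and Lock--Viaclovsky \cite{Kr,L,CS,LV}. In higher dimensions there are explicit solutions for groups of scalars \cite{Si,PP}, and Apostolov and Rollin \cite{AR} found orbifold solutions for cyclic groups. The difficulty of the general question is pointed out in \cite{ALM}.

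Our main concern is the case of non-isolated singularities. The closest results are those of Joyce \cite[Ch.~9]{J} and Conlon--Degeratu--Rochon \cite{CDR} on Ricci-flat quasi-ALE metrics. They require $\Gamma\subset SU(n)$ and a crepant resolution, and \eqref{sys} then reduces to a Monge-Amp\`ere equation. On compact varieties, Boucksom, Jonsson and Trusiani \cite{BJT} showed that coercivity of the Mabuchi energy lifts to resolutions of Fano type. In our situation the data do not decay along $\Sigma$, and the potential may be unbounded when $\Sigma$ has codimension two. We therefore use no energy functional.

Our proof has a parallel in Zhou's work \cite{Z} on the first boundary value problem for Abreu's equation. One solves modified equations, and estimates the determinant uniformly in the modification. In the Legendre variables this estimate needs only a one-sided bound for the right hand side, so a large term of the good sign, concentrated near a hypersurface, is harmless \cite[Lemma 3.2, \S7]{Z}. Here the analogous term is the curvature of a singular volume form along the exceptional divisor. We use the device, from \cite{TW} and \cite[\S8]{Z}, of cutting off the determinant equation in order to apply degree theory. The use of volume forms of Fano type is taken from \cite{BJT}. The use of an auxiliary Monge-Amp\`ere equation and the second order estimates are adapted from Chen and Cheng \cite{CC}.

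In Section 2 we introduce the modified system and a norm $N$ which allows sublinear growth of the potential. The main step is to show that $N\le1$ implies $N\le\frac12$. Assuming $N\le1$, we estimate the Green operator in Section 3 and the determinant in Section 4. The improvement is obtained in Section 5. Section 6 contains the higher order estimates, and Theorem \ref{main} is proved in Section 7. The resolution and the volume forms are constructed in the Appendix.

\section{A modified system}

Put $E=\pi^{-1}(\Sigma/\Gamma)$. We identify objects on $X\setminus E$ with invariant objects on $\C^n\setminus\Sigma$. The symbol $B_r=B_r(z)$ denotes a Euclidean ball with arbitrary centre, and also the corresponding subset of $X$. Integrals over the two differ by a factor at most $|\Gamma|$. The $L^p$ norms are taken with respect to $\beta^n$ in Sections 2--5.

The following proposition is proved in the Appendix.

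\begin{prop}\label{geom}
There are a projective resolution $\pi:X\to Y$, isomorphic over the smooth locus, reduced divisors $E=E_0\supset E_1\supset\dots\supset E_n=\emptyset$, and constants $p>1$, $C_0$ with the following property. For each $\delta\in(0,1)$ there are smooth closed $(1,1)$-forms $\eta_0,\dots,\eta_n$ and a smooth function $\Phi_0$ on $X$, and smooth functions $\varphi_j,\theta_j$ $(1\le j\le n)$ and $\Lambda_j\ge0$ $(0\le j\le n$, $\Lambda_n=0)$ on $X\setminus E$, such that:

{\rm(a)} $\eta_0=dd^c\Phi_0$, $0\le\eta_0\le C_0\beta$ and $|\Phi_0-|z|^2|\le C_0\delta^2$. On $X\setminus E$ we have $\eta_j=\eta_0+dd^c\varphi_j$, $\frac12\eta_0\le\eta_j\le C_\delta\eta_n$ and $\varphi_j\le C_\delta$. On $\{\rho\ge\delta\}$ we have $\Phi_0=|z|^2$ and $\varphi_j=\theta_j=0$.

{\rm(b)} $\eta_n$ is a complete K\"ahler metric of bounded geometry, the $\eta_j$ have bounded derivatives of all orders, and $\pi$ is a rough isometry.

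{\rm(c)} $dd^c\theta_j\ge-C_\delta\eta_{j-1}$ on $X\setminus E$.

{\rm(d)} With $h_*=\log(\eta_n^n/\beta^n)$, the functions $e^{h_*}$ and $e^{-\theta_j}$ have $L^p(B_1)$ norm at most $C_\delta$.

{\rm(e)} Any product of $n-1$ forms taken from $\eta_0,\dots,\eta_j$ vanishes on $E_j$, and $\int_{E\cap B_1}\eta_n^{n-1}\le C_\delta$.

{\rm(f)} The current $dd^c\Lambda_j+2\pi[E_j]$ is a bounded smooth form, $\int_{B_1}\Lambda_j(\beta^n+\eta_n^n)\le C_\delta$, and
$$|h_*|+|\varphi_j|\le C_\delta(1+\Lambda_0),\qquad h_*+\theta_j\le C_\delta(1+\Lambda_j).$$
\end{prop}

Take $\ep_0\ge\ep_1\ge\dots\ge\ep_n>0$ with sum $1$ and $\ep_0\ge\frac12$, and put
$$\om_0=\sum_{j=0}^n\ep_j\eta_j,\qquad \varphi=\sum_{j=1}^n\ep_j\varphi_j,\qquad h=\log\frac{\om_0^n}{\beta^n},\qquad T=\{\rho\le\delta\}.$$
Then $\om_0=\beta$ outside $T$, and $h-h_*$ is bounded. On $X\setminus E$ we have $\om_0=dd^c(\Phi_0+\varphi)$ and $\Ric(\om_0)=-dd^ch$. The parameters will be chosen small in the order $\delta,\ep_1,\dots,\ep_n$.

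Let $\om$ be a K\"ahler metric uniformly equivalent to $\om_0$. By (b), the Sobolev inequality of dimension $2n$ passes from $Y$ to a net in $Y$, and from there to $X$ \cite{Ka}. Hence the Green function of $\om$ is bounded by a multiple of $\dist^{2-2n}$, with a constant depending only on $\om_0$ and the constant of equivalence \cite[Ch.~4]{SC}. We denote the Green operator by $\G=(-\Delta_\om)^{-1}$. The set $T\cap B_r$, $r\ge1$, is covered by $Cr^{2n-4}$ unit balls. Therefore
\begin{equation}\label{green}
\G(u)=O\big((1+\rho)^{-2}\big)\quad\text{if $u$ is bounded and supported in }T.
\end{equation}

\begin{lem}\label{mp}
If $w$ is $\om$-subharmonic on $X\setminus E$, bounded above, and $\limsup_{\rho\to\infty}w\le0$, then $w\le0$.
\end{lem}

\begin{proof}
Since $E$ is polar, $w$ extends subharmonically to $X$. Suppose $M=\sup w>0$. Then $M-w\ge M/2$ on some set $\{\rho\ge L\}$. Every point of $X$ is within a bounded distance of a unit ball in this set. The weak Harnack inequality gives $\inf(M-w)>0$, a contradiction.
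\end{proof}

We use the following theorem of Cheng and Yau \cite{CY}. If $s>0$ and $u$ is bounded in $C^{k,1/2}(X)$, $k\ge3$, then
\begin{equation}\label{cy}
(\om_0+dd^c\zeta)^n=e^{u+s\zeta}\om_0^n
\end{equation}
has a unique solution $\zeta=\zeta[u]$ which is bounded in $C^{k+2,1/2}(X)$ and defines a metric uniformly equivalent to $\om_0$. The bounds depend only on $s$, $\om_0$ and the norm of $u$. By the maximum principle, $s\sup|\zeta[u]-\zeta[u']|\le\sup|u-u'|$.

For $s\in(0,1)$ choose $\chi\in C_0^\infty(X)$ with $0\le\chi\le1$, $\chi=1$ on $\{|z|\le1/s\}$, and derivatives bounded independently of $s$. For $t\in[0,1]$ the modified system is
\begin{equation}\label{mod}
\om=\om_0+dd^c\psi,\quad \psi=\zeta[f],\quad f=\chi F,\quad F=-t\,\G\big(\tr_\om\Ric(\om_0)\big).
\end{equation}
Its solutions are smooth with bounded derivatives, by Schauder estimates.

We attach an auxiliary potential to $f$. Let $\kappa$ be a smooth invariant function with bounded derivatives, such that $0\le\kappa\le1$, $\kappa=1$ on $T$, $\kappa=0$ on $\{\rho\ge2\delta\}$ and $|\nabla\kappa|\le C/\delta$. Let $\sigma_0:\mathbb R\to\mathbb R$ be smooth and nondecreasing, with $\sigma_0(a)=a$ for $a\le2n$ and $\sigma_0\le3n$. Put
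\begin{equation}\label{xi}
\sigma=3n\kappa+(1-\kappa)\sigma_0(f),\qquad \xi=\zeta[f+\sigma].
\end{equation}

Let $d(x,y)$ be the distance in $Y$ between $\pi(x)$ and $\pi(y)$. With $\alpha=1-\frac1{2n}$, define
$$N(\zeta)=\max\Big\{\sup_{x,y\in X}\frac{|\zeta(x)-\zeta(y)|}{(1+d(x,y))^\alpha},\ \ s^{\alpha/2}\sup_X|\zeta|\Big\}.$$
We call a solution of \eqref{mod} \emph{admissible} if $N(\psi)\le1$ and $N(\xi)\le1$. Then $|s\psi|,|s\xi|\le s^{1-\alpha/2}$.

We shall also use the functions $D_y=\Phi_0-|z|^2+d(\cdot,y)^2$. Since $|z|^2-d(\cdot,y)^2$ lifts to a maximum of affine functions on $\C^n$, we have
\begin{equation}\label{Dy}
dd^cD_y\le\eta_0\ \text{ as currents on }X,\qquad |D_y-d(\cdot,y)^2|\le C_0\delta^2.
\end{equation}

In Sections 3--5, the constants $c,C$ depend only on $\Gamma$ and the resolution unless stated otherwise, and $C_\delta$ may also depend on $\delta$. They never depend on $\ep_j$, $s$, $t$ or the solution.

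\section{Estimates for the Green operator}

In this section and the next, $\om$ is an admissible solution and $\Delta=\Delta_\om$. We have no uniform pointwise bound for $\om$ yet. As a substitute, we find a slowly growing function whose Laplacian dominates the deviation of $\om$ from $\beta$. Let $\lambda_1,\dots,\lambda_n$ be the eigenvalues of $\beta$ with respect to $\om$, and put
$$Q=\sum_i|\lambda_i-1|+1_T\tr_\om\om_0,\qquad Z=\xi-2\psi+\tfrac14(|z|^2-\Phi_0).$$
Note that $|Z(z)-Z(y)|\le C(1+|z-y|)^\alpha$.

\begin{lem}\label{Z}
For every $a>0$ there are $K,s_0>0$, depending only on $a$ and $n$, such that $Q\le a+K\Delta Z$ on $X\setminus E$ if $s<s_0$.
\end{lem}

\begin{proof}
By the arithmetic-geometric mean inequality, $\Delta(\xi-\psi)\ge\sigma+s(\xi-\psi)$. Also $-\Delta\psi=\tr_\om\om_0-n$. On $T$ we have $\sigma=3n$ and $\eta_0\le2\om_0$, so
$$\Delta Z\ge n+\tfrac12\tr_\om\om_0+\tfrac14\sum\lambda_i\ge\tfrac14Q .$$
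Outside $T$ we have $\sigma\ge\sigma_0(f)$ and $\sum\log\lambda_i=-f-s\psi$. If $f>2n$ and $s$ is small, then $\Delta Z\ge\frac n2+\sum\lambda_i\ge\frac12Q$. If $f\le2n$, then
$$\Delta Z\ge\sum(\lambda_i-1-\log\lambda_i)-3s^{1-\alpha/2}.$$
Choose $K\ge4$ with $|\lambda-1|\le\frac a{2n}+K(\lambda-1-\log\lambda)$ for all $\lambda>0$, and then choose $s_0$.
\end{proof}

For a function $u$ on $\C^n$, let $\overline u$ be the sum of its $\Gamma$-translates.

\begin{lem}\label{barrier}
There are $r_0\ge1$ and $s_0>0$, depending only on $\Gamma$, with the following property. Let $V$ be an affine complex subspace of codimension $m\ge2$, let $1\le k\le2m-3$ and $r\ge r_0$, and put $\ell=(r^2+\dist(\cdot,V)^2)^{1/2}$. If $s<s_0$, then
$$\G\Big((1+Q)\,\overline{\ell^{-k-2}}\Big)\le C\,\overline{\ell^{-k}}\quad\text{on }X.$$
\end{lem}

\begin{proof}
The function $u=-\ell^{-k}$ satisfies $\Delta_\beta u\ge c\ell^{-k-2}$ and $|D^2u|\le C\ell^{-k-2}$. Hence $\Delta u\ge(c-CQ)\ell^{-k-2}$. For $y,z\notin\Sigma$ with $|z-y|<\ell(y)/2$, put
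$$v_y(z)=u(z)+\ell(y)^{-k-2}\Big(MK\big(Z(z)-Z(y)\big)-b|z-y|^2\Big),$$
where $K$ is given by Lemma \ref{Z}. Here $\frac12\le\ell(z)/\ell(y)\le\frac32$, and $\Delta|z-y|^2\le n+Q$. Choose $b>0$ small, then $M$ large, and then the number $a$ in Lemma \ref{Z} small. We obtain
\begin{equation}\label{vy}
\Delta v_y\ge c\,(1+Q)\,\ell^{-k-2}.
\end{equation}

Let $v(z)=\sup_yv_y(z)$. Then $v(z)\ge v_z(z)=u(z)$. If $r_0$ is large, the growth bound for $Z$ shows that $v_y(z)<u(z)$ for $|z-y|\ge\ell(y)/4$, and that $v\le u+C\ell^{\alpha-k-2}\le0$. Thus $v$ is locally the supremum of a fixed equicontinuous family of solutions to \eqref{vy}. It therefore satisfies \eqref{vy} on $\C^n\setminus\Sigma$ in the sense of distributions.

The bounded function $-\overline v\ge0$ extends to a superharmonic function on $X$. It dominates the Green potential of its Riesz measure, and $-\overline v\le\overline{\ell^{-k}}$. This proves the inequality on $X\setminus E$. It holds on $E$ because Green potentials are lower semicontinuous.
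\end{proof}

From now on $s<s_0$. Taking $k=1$, $r=r_0$ and summing over the components $V$ of $\Sigma$, we get
\begin{equation}\label{tube}
\G(1_T\tr_\om\om_0)\le C.
\end{equation}

Next consider the measures $\mu_j=2\pi n[E_j]\wedge\om^{n-1}$. The function $\G(\mu_j)-\Lambda_j$ has bounded Laplacian and bounded integrals over unit balls, so it is bounded. By (f) we may fix $b_\delta>0$ so that, with
$$G_j=b_\delta\,\G(\mu_j),$$
the functions $|h|-G_0$ and $h+\theta_j-G_j$ are bounded above. These upper bounds may depend on the solution. Note that $G_j\ge0$ is harmonic outside $E$, that $G_n=0$, and that $G_0$ tends to $+\infty$ at $E$ and to $0$ as $\rho\to\infty$.

\begin{lem}\label{flux}
For $0\le j<n$ and $r\ge1$,
$$\int_{B_r}G_j\,(1+\tr_\om\beta)\,\om^n\le C_\delta\,\ep_{j+1}\,r^{2n-2}.$$
\end{lem}

\begin{proof}
Let $S=[E_j]\wedge\om^i\wedge\om_0^{n-2-i}$ and $\vartheta=(L^2-D_y)_+$. By \eqref{Dy}, $dd^c\vartheta\ge-\eta_0$. If $M$ is the maximum of $\psi$ on the support of $\vartheta$, then
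$$\int\vartheta\,\om\wedge S=\int\vartheta\,\om_0\wedge S+\int(\psi-M)\,dd^c\vartheta\wedge S\le C(L)\int_{\operatorname{supp}\vartheta}\om_0\wedge S.$$
Applying this $n-1$ times and using (e), we obtain $\mu_j(B_1)\le C_\delta\ep_{j+1}$. Hence $\mu_j(B_R)\le C_\delta\ep_{j+1}R^{2n-4}$ for $R\ge1$.

We may assume $r\ge r_0$. Apply Lemma \ref{barrier} with $V$ the centre of $B_r$ and $k=2n-3$. By the symmetry of the Green function,
$$r^{1-2n}\int_{B_r}G_j(1+Q)\,\om^n\le C_\delta\int\overline{\ell^{3-2n}}\,d\mu_j\le C_\delta\,\ep_{j+1}\sum_{i\ge0}(2^ir)^{-1}.$$
Since $\tr_\om\beta\le n+Q$, the lemma follows.
\end{proof}

\section{Determinant estimates}

We compare $\om^n$ with each of the volume forms $e^{-\theta_j}\beta^n$. Put $\theta_0=0$ and
$$w_j=F+t(h+\theta_j),\qquad 0\le j\le n.$$

\begin{lem}\label{onesided}
We have $|w_0|\le G_0$, and $w_j\le G_j+C_\delta/\ep_{j-1}$ for $1\le j\le n$.
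\end{lem}

\begin{proof}
The function $w_0$ is harmonic on $X\setminus E$. Lemma \ref{mp}, applied to $\pm w_0-G_0$, gives the first assertion. By (a), (c) and $\ep_{j-1}\eta_{j-1}\le\om_0$,
$$\Delta w_j=t\Delta\theta_j\ge-\frac{C_\delta}{\ep_{j-1}}\,1_T\tr_\om\om_0\quad\text{on }X\setminus E.$$
Apply Lemma \ref{mp} to $w_j-G_j-C_\delta\ep_{j-1}^{-1}\G(1_T\tr_\om\om_0)$ and use \eqref{tube}.
\end{proof}

\begin{rem}
Only a lower bound for $dd^c\theta_j$ was used, as in the determinant estimate of \cite[Lemma 3.2]{Z}. This is why the constant involves $\ep_{j-1}$ and not $\ep_j$, which allows us to choose the parameters one after another.
\end{rem}

Fix $q\in(1,p)$. We consider the following conditions on a density $g$, required for all centres of the balls:
\begin{align}
&\|g\|_{L^q(B_1)}\le A,\label{H1}\\
&r^{-2n}\int_{B_r}|g-1|\,\beta^n\le\tau\,r^{\alpha-2}\qquad\text{for all }r\ge1.\label{H2}
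\end{align}

\begin{prop}\label{det}
There are a constant $A$ and a function $\tau(\delta)$, tending to $0$ with $\delta$, such that the following holds. Suppose that each $\ep_{j+1}$, $0\le j<n$, is sufficiently small in terms of $\delta,\ep_1,\dots,\ep_j$. Then $e^h$ and $e^{h+3n\kappa}$ satisfy \eqref{H1} and \eqref{H2} with $\tau=\tau(\delta)$. So do $e^{h+f}$ and $e^{h+f+\sigma}$, for every admissible solution with $s<s_0$.
\end{prop}

\begin{proof}
The proof has three steps.

(i) We first prove \eqref{H1}. By (a), $e^h\le C_0^n+C_\delta\ep_1e^{h_*}$. Hence $\|e^h\|_{L^p(B_1)}\le C$ if $\ep_1$ is small. Since $\sigma\le3n$, it remains to treat $g=e^{h+f}$. For every $j$,
$$g=e^{\chi w_j}\,e^{(1-\chi t)h-\chi t\theta_j}\le e^{(w_j)_+}\big(e^h+e^{-\theta_j}\big).$$
On $\{G_0\le1\}$ this gives $g\le e(e^h+1)$. As $G_n=0$, the rest of $X$ is covered by the sets
$$S_j=\{G_j>1,\ G_{j+1}\le1\},\qquad 0\le j<n.$$
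By Lemma \ref{onesided}, (d) and Lemma \ref{flux},
$$\|g\|_{L^p(S_j\cap B_1)}\le C_\delta\,e^{C_\delta/\ep_j},\qquad \|g\|_{L^1(S_j\cap B_1)}\le C_\delta\,\ep_{j+1}.$$
Recall that $\ep_0\ge\frac12$. By interpolation, $\|g\|_{L^q(S_j\cap B_1)}\le1$ when $\ep_{j+1}$ is small in terms of the earlier parameters.

(ii) Lemma \ref{flux} controls the $\om$-volume of $\{G_0>1\}$. We also need its Euclidean volume. Let $\Psi(a)=a-a^2/2$ for $a\le1$ and $\Psi(a)=\frac12$ for $a\ge1$. Then $\Psi(G_0)$ is locally $C^{1,1}$ on $X$, and
$$\Delta\Psi(G_0)=-1_{\{G_0<1\}}|\nabla G_0|_\om^2 .$$
Test this with $\overline\vartheta$, where $\vartheta$ is a standard cut-off function for $B_r\subset B_{2r}$. The function $\overline\vartheta$ is a difference of continuous plurisubharmonic functions on $X$, so $dd^c\overline\vartheta\wedge\om^{n-1}$ has no mass on $E$. By Lemma \ref{flux},
$$\int_{B_r\cap\{G_0<1\}}|\nabla G_0|^2_\om\,\om^n\le\frac C{r^2}\int_{B_{2r}}G_0\tr_\om\beta\ \om^n\le C_\delta\,\ep_1r^{2n-4}.$$
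The function $\Phi_0+\varphi+\psi$ extends plurisubharmonically to $\C^n$. On each ball $B_2$ it differs from $|z|^2$, up to a constant, by at most $C_\delta$ in $L^1$. Hence $\int_{B_r\setminus\Sigma}\tr_\beta\om\ \beta^n\le C_\delta r^{2n}$.

Put $u=(1-\kappa)\min(G_0,1)$. On $\{G_0<1\}\setminus T$ the forms $\om^n$ and $\beta^n$ are comparable, and $|\nabla G_0|_\beta^2\le\tr_\beta\om\,|\nabla G_0|^2_\om$. By the Cauchy--Schwarz inequality, for small $\ep_1$,
$$\int_{B_r}|\nabla u|_\beta\,\beta^n\le C\delta^3r^{2n-4}+C_\delta\,\ep_1^{1/2}r^{2n-2}\le C\delta\,r^{2n-2}.$$
By the Poincar\'e inequality, the means of $u$ over $B_r$ and $B_{2r}$ differ by at most $C\delta/r$. These means tend to zero as $r\to\infty$, so the mean over $B_r$ is at most $C\delta/r$. The Sobolev--Poincar\'e inequality now gives
\begin{equation}\label{vol}
r^{-2n}\big|B_r\cap\{G_0>1,\ \rho\ge2\delta\}\big|\le C(\delta/r)^{\frac{2n}{2n-1}}\le C\delta\,r^{\alpha-2}.
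\end{equation}

(iii) Let $g$ be any of the four densities. By \eqref{H1} and H\"older's inequality,
$$\int_{B_r\cap\{\rho<2\delta\}}|g-1|\,\beta^n\le C\delta^{4-4/q}r^{2n-4}.$$
On $\{\rho\ge2\delta\}$ the first two densities equal $1$. There $h=0$ and $|f|\le G_0$, so the other two satisfy
$$|g-1|\,\beta^n\le CG_0\,\om^n+1_{\{G_0>1\}}\beta^n .$$
Now \eqref{H2} follows from Lemma \ref{flux} and \eqref{vol}, if $C_\delta\ep_1\le\delta$.
\end{proof}

\section{Oscillation of the potential}

This section concerns only the equation \eqref{cy}. We use the comparison principle of Bedford and Taylor \cite{BT}, and two further results.

The first is Ko\l odziej's theorem \cite{Ko}. If $B$ is a ball, $q'>1$ and $0\le g\in L^{q'}(B)$, there is a unique plurisubharmonic $v\in C(\overline B)$ with $(dd^cv)^n=g\beta^n$ and $v=0$ on $\partial B$. It satisfies $\sup|v|\le C(B,q')\|g\|_{L^{q'}}^{1/n}$.

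The second is a Liouville theorem. If $|z|^2+\zeta$ is a continuous plurisubharmonic function on $\C^n$ with Monge-Amp\`ere measure $\beta^n$, and $\zeta=o(|z|)$ at infinity, then $\zeta$ is constant. As observed by Wang \cite{W2}, this follows from Savin's small perturbation theorem \cite{Sa}, which shows that $R^{-2}\zeta(R\,\cdot)\to0$ in $C^2(B_{1/2})$.

\begin{prop}\label{osc}
Given $A$, there are $\tau_0>0$ and a positive function $\ep_*(\delta)$ such that the following holds for $\delta,s<\tau_0$ and $\ep_1<\ep_*(\delta)$. If $u$ is smooth and bounded with all its derivatives, and both $e^h$ and $e^{h+u}$ satisfy \eqref{H1} and \eqref{H2} with $\tau=\tau_0$, then $N(\zeta[u])\le\frac12$.
\end{prop}

\begin{proof}
The hypotheses hold along the segment of densities from $e^h$ to $e^{h+u}$. Along it $N$ is continuous and starts at $0$. So it suffices to exclude $\frac12<N(\zeta[u])\le1$.

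We first choose $\ep_*$. By (a) and (b), each $x\in X$ is the centre of a coordinate ball $U_x$, of radius depending only on $\delta$, with two properties. Its image in $Y$ has diameter at most $\delta$, and the value at $x$ of any $\om_0$-plurisubharmonic function exceeds its mean over $U_x$ by at most $\delta$. By (f), we can take $\ep_*$ so small that $\ep_0\ge1-\delta$, $\|\varphi\|_{L^1(B_1)}\le\delta$, and
\begin{equation}\label{thin}
|U_x\cap\{|\varphi|>\delta\}|\le\delta\,|U_x|\quad\text{for all }x.
\end{equation}

Suppose that there are solutions $\zeta_i$, with densities $g_i=e^{h_i+u_i}$ and $\delta_i,s_i,\tau_i\to0$, such that $\frac12<N(\zeta_i)\le1$. If the first term in $N$ exceeds $\frac12$, choose $x_i,y_i$ with
\begin{equation}\label{pair}
|\zeta_i(x_i)-\zeta_i(y_i)|>\tfrac12r_i^\alpha,\qquad r_i=1+d(x_i,y_i).
\end{equation}
Otherwise put $r_i=s_i^{-1/2}$ and choose $x_i$ with $|\zeta_i(x_i)|>\frac12r_i^\alpha$. In both cases $c_i=s_ir_i^2$ is bounded. Let $z_i\in\C^n$ lie over $\pi(x_i)$. We pass to subsequences freely.

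\vskip6pt
\noindent{\it Case I: $r_i\to\infty$.}
Put $\hat\zeta_i(z)=r_i^{-\alpha}\zeta_i(z_i+r_iz)$ and $a_i=r_i^{\alpha-2}$. Then
$$|\hat\zeta_i(z)-\hat\zeta_i(z')|\le(r_i^{-1}+|z-z'|)^\alpha,\qquad |\hat\zeta_i|\le c_i^{-\alpha/2}.$$
Let $c_i\to c_\infty$. After subtracting constants if $c_\infty=0$, the $\hat\zeta_i$ converge locally uniformly to an $\alpha$-H\"older function $\hat\zeta$. If $c_\infty>0$, it is bounded and not zero. If $c_\infty=0$, it is not constant.

The rescaled sets $\Sigma$ converge to a finite, possibly empty, union $\Sigma'$ of proper affine subspaces. On a closed ball disjoint from $\Sigma'$, equation \eqref{cy} and \eqref{H2} give
$$(\beta+a_idd^c\hat\zeta_i)^n=\big(1+a_ic_\infty\hat\zeta+o(a_i)\big)\beta^n\quad\text{in }L^1.$$
Suppose a smooth function $P$ touches $\hat\zeta$ strictly from below at the centre of such a ball. For small $b>0$ and large $i$, the set $W_i=\{\hat\zeta_i<P+b\}$ is relatively compact in the ball, and its volume is bounded below independently of $i$. By the comparison principle,
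$$\int_{W_i}(\beta+a_idd^cP)^n\le\int_{W_i}(\beta+a_idd^c\hat\zeta_i)^n .$$
Subtract $\int_{W_i}\beta^n$, divide by $a_i$, and let $i\to\infty$ and then $b\to0$. We get $\Delta_\beta P\le c_\infty\hat\zeta$ at the centre. The same argument applies to test functions from above.

Thus $\Delta_\beta\hat\zeta=c_\infty\hat\zeta$ outside $\Sigma'$, and hence on $\C^n$, since $\Sigma'$ is polar. If $c_\infty>0$, a bounded solution vanishes. If $c_\infty=0$, a solution of sublinear growth is constant. This is a contradiction.

\vskip6pt
\noindent{\it Case II: $r_i$ is bounded.}
Now \eqref{pair} holds. We may assume that each sequence $|\gamma z_i-z_i|$ is bounded or tends to infinity. The elements of the first kind form a subgroup $\Gamma'$. Moving $z_i$ by a bounded distance, we may assume that $\Gamma'$ fixes $z_i$. Then $B_L(z_i)/\Gamma'$ embeds in $Y$ for each $L$ and large $i$. We identify these balls by translation, and subtract $\zeta_i(x_i)$ from $\zeta_i$.

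The functions $\Phi_0+\varphi+\zeta_i$ are plurisubharmonic. Hence $\zeta_i\to\zeta$ in $L^1_{loc}$, where $\zeta$ is $\Gamma'$-invariant, $|z|^2+\zeta$ is plurisubharmonic and $|\zeta|\le C(1+|z|)^\alpha$. We claim that the convergence is locally uniform, including at the points of $E$. Let $\zeta^\nu$ be the radial mollification of $\zeta$ at scale $\nu$, and fix a compact set $K$.

By the submean inequality on $\C^n$, we have $\zeta_i\le\zeta^\nu+C\nu^2+o(1)$ locally uniformly on $\{|\varphi|\le\delta_i\}$. By \eqref{thin} and the local boundedness of $\zeta_i$, the same inequality holds at all points over $K$.

For the lower bound, fix $a\in(0,1)$ and a point $y$ over $K$. On a large ball $B_L$ put $U=\{\zeta_i<\zeta^\nu-a\}$, and solve
$$(dd^cv)^n=1_U\,(\om_0+dd^c\zeta_i)^n\ \text{ in }B_L,\qquad v=0\ \text{ on }\partial B_L.$$
The solution is $\Gamma'$-invariant, so it defines a continuous plurisubharmonic function on the part of $X$ over $B_L$. Consider there
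$$P=(1-a)\big(\zeta^\nu+|z|^2-\Phi_0\big)-\tfrac a2D_y+v-C_Ka .$$
Choose $C_K$ depending only on $K$, and then $L$ depending on $K$ and $a$. By the growth bounds we can arrange that $P\le\zeta^\nu-a$ everywhere and $P<\zeta_i$ on the boundary. By \eqref{Dy} and $\ep_0\eta_0\le\om_0$, for large $i$,
$$\om_0+dd^cP\ge\tfrac a4\,\om_0+dd^cv .$$
On the open set $\{\zeta_i<P\}\subset U$ we therefore have
$$(\om_0+dd^cP)^n\ge(\om_0+dd^c\zeta_i)^n+(a/4)^n\om_0^n .$$
By the comparison principle this set is empty.

Now $\limsup_i|U|\le Ca^{-1}\|\zeta-\zeta^\nu\|_{L^1(B_L)}$. By \eqref{H1}, H\"older's inequality and Ko\l odziej's estimate with $1<q'<q$, we have $|v|\le a$ for $\nu$ small and $i$ large. Evaluating $\zeta_i\ge P$ at $y$ gives $\zeta_i\ge\zeta^\nu-C_K'a$ over $K$. The claim follows.

Thus $\zeta$ is continuous. By \eqref{H2} and the continuity of the Monge-Amp\`ere operator under uniform convergence, $(\beta+dd^c\zeta)^n=\beta^n$ outside a finite union of proper affine subspaces. These are pluripolar, so the equation holds on $\C^n$. By the Liouville theorem $\zeta$ is constant, which contradicts \eqref{pair}.
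\end{proof}

We now fix $\delta$, and then $\ep_1,\dots,\ep_n$, so that $\tau(\delta)\le\tau_0$ and Propositions \ref{det} and \ref{osc} both apply. We have proved:

\begin{theo}\label{gap}
For small $s$, every admissible solution of \eqref{mod} satisfies $N(\psi)\le\frac12$ and $N(\xi)\le\frac12$. Moreover, the solution $f=0$ at $t=0$ is admissible.
\end{theo}

\section{Interior estimates}

From now on constants may depend on $\om_0$, but not on $s$ or $t$. For an admissible solution, \eqref{tube} gives
\begin{equation}\label{Fbd}
|F|\le C,\qquad C^{-1}\om_0^n\le\om^n\le C\om_0^n .
\end{equation}
We adapt the estimates of Chen and Cheng \cite{CC}, allowing for the cut-off $\chi$ and for the growth of $\psi$. Put $S=\tr_{\om_0}\om$ and $S'=\tr_\om\om_0$. By \eqref{Fbd}, both are bounded below, and each is bounded by a multiple of the $(n-1)$-th power of the other. A subscript $0$ refers to $\om_0$. In this section balls are geodesic balls of $\om_0$.

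\begin{lem}\label{Lp}
For every $m\ge2$, the integral of $S^{m+1}\om_0^n$ over any unit ball is at most $C_m$.
\end{lem}

\begin{proof}
Let $x_0$ be the centre. Choose a smooth function $\ell$ such that $\ell-\dist_0(\cdot,x_0)$, $\nabla\ell$ and $\nabla^2\ell$ are bounded independently of $x_0$. Put
$$y=S\exp\big(-MF+F^2-\lambda(\psi-\psi(x_0))-\ell\big).$$
The Aubin--Yau inequality gives $\Delta\log S\ge S^{-1}\Delta_0f-CS'$, and $|\Delta F|\le CS'$. If $\lambda$ is large in terms of $M$, it follows that
$$\Delta y\ge y\big(S^{-1}\Delta_0f+2|\nabla F|_\om^2+S'-C\big).$$
Define $H$ by $e^H\om_0^n=yS^{-1}\om^n$. Since $y$ decays exponentially, we may multiply by $y^m\om^n$ and integrate:
\begin{equation}\label{int}
\int\Big(my^{m-1}|\nabla y|^2_\om+y^{m+1}\big(2|\nabla F|_\om^2+S'-C\big)\Big)\om^n+\int y^me^H\Delta_0f\,\om_0^n\le0 .
\end{equation}

Put $b=M-\chi-2F$ and $a=\chi/b$, with $M$ so large that $b\ge M/2$. Differentiating $H$ gives $\Delta_0H\ge-b\,\Delta_0F-CS$. Hence
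$$\Delta_0f\ge\chi\Delta_0F-|\nabla F|_0^2-C\ge-a\,\Delta_0H-|\nabla F|_0^2-CS .$$
Integrating by parts and completing the square in $\nabla H$,
$$-\int y^me^Ha\,\Delta_0H\,\om_0^n\ge-\frac12\int e^H\Big(m^2a\,y^{m-2}|\nabla y|_0^2+y^m\frac{|\nabla a|_0^2}a\Big)\om_0^n .$$
As $\chi\ge0$ has bounded Hessian, $|\nabla\chi|_0^2\le C\chi$. So for large $M$ we have $ma\le1$ and $|\nabla a|_0^2/a\le C+|\nabla F|_0^2$. Since $|\nabla\cdot|_0^2\le S|\nabla\cdot|^2_\om$, the gradient terms are absorbed in \eqref{int}. We are left with $\int y^{m+1}(S'-C)\,\om^n\le0$. Therefore
$$\int y^{m+1}\om^n\le C'\int_{\{S'\le C+1\}}y^{m+1}\om^n .$$
On the last set $S$ is bounded. The last integral is bounded, because $N(\psi)\le1$, $\alpha<1$ and $X$ has polynomial volume growth.
\end{proof}

\begin{lem}\label{higher}
Every admissible solution with $s<s_0$ satisfies $C^{-1}\om_0\le\om\le C\om_0$ and $|\nabla_0^k\om|+|\nabla_0^kF|\le C_k$ for all $k$.
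\end{lem}

\begin{proof}
Below, $l$ denotes various exponents depending only on $n$. Let $u=\frac12\chi F+\gamma F^2$, with $\gamma>0$ small. Computing with respect to $\om$, the Bochner formula gives
\begin{align*}
e^{-u}\Delta(e^u|\nabla F|^2)={}&|F_{ij}+u_iF_j|^2+|F_{i\bar j}|^2+2\,{\rm Re}\,(u_{\bar i}F_{i\bar j}F_j)+R_{i\bar j}F_{\bar i}F_j\\
&+2\,{\rm Re}\,\langle\nabla\Delta F,\nabla F\rangle+|\nabla F|^2\Delta u .
\end{align*}
Here $\Ric(\om)=\Ric(\om_0)-dd^c(\chi F)-s(\om-\om_0)$. The terms $\chi F_{i\bar j}F_{\bar i}F_j$ in the third and fourth summands cancel. The remaining term of this type is
$$4\gamma FF_{i\bar j}F_{\bar i}F_j\ge-\tfrac12|F_{i\bar j}|^2-8\gamma^2F^2|\nabla F|^4 .$$
We also have
$$\Delta u\ge2\gamma|\nabla F|^2-CS^l(1+|\nabla F|),\qquad |\nabla\Delta F|\le CS^l(1+|\nabla_0\om|_0).$$
Choose $\gamma$ with $8\gamma F^2\le1$. The term $\gamma|\nabla F|^4$ absorbs the cubic terms in $\nabla F$, and we get
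$$\Delta(e^u|\nabla F|^2)\ge c|F_{i\bar j}|^2-CS^l\big(1+|\nabla F|^2+|\nabla_0\om|_0|\nabla F|\big).$$
On the other hand, Yau's computation gives
$$\Delta S\ge S^{-2}|\nabla_0\om|_0^2-CS|F_{i\bar j}|-CS^l(1+|\nabla F|).$$
Hence $P=e^u|\nabla F|^2+S$ satisfies $\Delta P\ge-CS^lP$.

For $m\ge2$ and a cut-off function $\vartheta$ in a unit ball, it follows that
$$\int|\nabla(\vartheta P^{m/2})|_\om^2\,\om_0^n\le Cm^2\int S^l(\vartheta^2+|\nabla\vartheta|_0^2)P^m\,\om_0^n .$$
Choose $1<b_1<2<b_2<b_1^*=2nb_1/(2n-b_1)$. By Lemma \ref{Lp} and the H\"older and Sobolev inequalities,
$$\|\vartheta P^{m/2}\|_{L^{b_1^*}}\le Cm\,(1+\sup|\nabla\vartheta|_0)\,\|P^{m/2}\|_{L^{b_2}(\operatorname{supp}\vartheta)} .$$
Moser iteration and the usual interpolation bound the supremum of $P$ on the half ball by its $L^1$ norm on the ball. This norm is bounded, as one sees by testing the equation for $F$ with $\vartheta^2F$ and using Lemma \ref{Lp}.

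Thus $S$ and $|\nabla F|$ are bounded. A solution of the complex Monge-Amp\`ere equation with bounded Laplacian and positive H\"older continuous right hand side satisfies an interior H\"older estimate for its second derivatives \cite{W1}. The higher estimates follow by applying Schauder theory to the two equations in turn.
\end{proof}

\section{Approximation}

\begin{lem}\label{exist}
For small $s$, the system \eqref{mod} has an admissible solution with $t=1$.
\end{lem}

\begin{proof}
Let $\mathcal B$ be the Banach space of functions $f\in C^{4,1/2}(X)$ which vanish outside the support of $\chi$. For $f\in\mathcal B$, define $\psi=\zeta[f]$, $\om=\om_0+dd^c\psi$ and $\xi$ as in Section 2, and put
$$\mathcal T(f)=-\chi\,\G\big(\tr_\om\Ric(\om_0)\big).$$
By the estimates for \eqref{cy}, by \eqref{green} and by Schauder theory, $\mathcal T$ maps bounded sets to bounded sets of $C^{6,1/2}$. So it is compact. It is continuous, because the solution of the linear equation which decays as in \eqref{green} is unique by Lemma \ref{mp}. The solutions of \eqref{mod} are the fixed points of $t\mathcal T$.

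Consider the bounded open set
$$\mathcal O=\{f\in\mathcal B:\ \|f\|<M,\ N(\psi)<1,\ N(\xi)<1\}.$$
By Theorem \ref{gap} it contains $0$. By Theorem \ref{gap} and Lemma \ref{higher}, $t\mathcal T$ has no fixed point on $\partial\mathcal O$ when $M$ is large. The Leray--Schauder degree of $I-t\mathcal T$ on $\mathcal O$ is therefore $1$ for all $t\in[0,1]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $s\to0$ in Lemma \ref{exist}. Then $s\psi\to0$ uniformly and $\chi\to1$ locally. By Lemma \ref{higher}, after subtracting constants from the potentials, a subsequence converges in $C^\infty_{loc}$ to a solution of \eqref{sys}. The limit $\om$ is scalar-flat and satisfies the bounds of Lemma \ref{higher}. So it is complete and of bounded geometry. Since the approximating metrics are uniformly equivalent, \eqref{green} holds uniformly, and
$$|F|\le C(1+\rho)^{-2},\qquad |\psi(x)-\psi(y)|\le(1+d(x,y))^\alpha .$$

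It remains to prove \eqref{decay} where $\rho$ is large. Rescale the ball $B=B_{\rho(z)/4}(z)$ to unit size. There $F$ solves a uniformly elliptic equation, so it is uniformly H\"older continuous. By \cite{W1} and Schauder theory, all rescaled derivatives of $\om$ are bounded, and $\nabla^kF=O(\rho^{-2-k})$. We regard the first equation of \eqref{sys} as the linear equation $a^{i\bar j}\psi_{i\bar j}=F$, with $a=\int_0^1(\beta+b\,dd^c\psi)^{-1}db$. This gives
\begin{equation}\label{sch}
|\nabla^k\psi(z)|\le C_k\,\rho^{-k}\big(1+\osc_B\psi\big),\qquad k\ge1.
\end{equation}
In particular $dd^c\psi=O(\rho^{\alpha-2})$, and so
$$\Delta_\beta\psi=F+O(|dd^c\psi|^2)=O(\rho^{-2}).$$

Put $u=\Phi_0+\varphi+\psi-|z|^2$ on $\C^n$. It equals $\psi$ outside $T$, and $u+|z|^2$ is plurisubharmonic. Hence $\Delta_\beta u$ is a measure whose total variation on $B_1(y)$ is at most $C(1+\rho(y))^{-2}$. Its convolution with the gradient of the Newtonian kernel converges, and is the gradient of a function whose mean over $B_R(0)$ in absolute value is $O(\log R)$. This function differs from $u$ by a harmonic function of sublinear growth, that is, by a constant. Summing over the components $V$ of $\Sigma$, we obtain
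$$|\nabla\psi(z)|\le C\sum_V\int_{\C^n}\frac{dy}{|z-y|^{2n-1}\dist(y,V)^2}\le\frac C{\rho(z)} .$$
The last inequality follows by scaling, since $V$ has real codimension at least four. Thus $\osc_B\psi\le C$, and \eqref{sch} gives \eqref{decay}.
\end{proof}

\begin{rem}
The proof gives a solution in the class $\sum\ep_j[\eta_j]$ whenever $\ep_1,\dots,\ep_n$ are successively small enough. We do not prove uniqueness. Nor do we prove that $\om$ converges to product metrics at infinity along the strata of $\Sigma$, as is required in the definition of quasi-ALE metrics in \cite{J}.
\end{rem}

\section{Appendix: The resolution}

Here we prove Proposition \ref{geom}. Let $\A$ be the set of fixed subspaces of subgroups of $\Gamma$, including $\C^n$. For $V\in\A$, let $\Gamma_V$ be its pointwise stabilizer, let $\rho_V=\dist(\cdot,V)$, and let $\Omega_V$ be the set of points whose stabilizer lies in $\Gamma_V$. A function on a complex space is called smooth if it extends smoothly under local embeddings.

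\vskip6pt
(i) {\it A tower of modifications.}
Put $Z_0=\C^n$. For $1\le j\le n-1$, let $Z_j$ be the blow-up of $Z_{j-1}$ along the strict transforms of the members of $\A$ of dimension $j-1$. By \cite{DP}, these centres are smooth and disjoint. The preimage of $\Sigma$ in $Z_{n-1}$ is a simple normal crossing divisor, and its components through a point correspond to a chain in $\A$.

The stabilizers in $Z_{n-1}$ are abelian, compare \cite{BG}. Indeed, a stabilizer preserves each component through the point, and acts on its normal line by a character. If $\gamma$ is killed by all these characters, its fixed locus is not contained in the divisor, so $\gamma=1$.

Put $X_j=Z_j/\Gamma$ for $j\le n-1$. Let $X=X_n$ be the functorial resolution of $X_{n-1}$ \cite[Theorem 3.36]{Kol}. It is projective, it is an isomorphism over the smooth locus, and it commutes with smooth morphisms. In particular it is equivariant under actions of algebraic groups. Since $X_{n-1}$ is \'etale locally toric, $X\to X_{n-1}$ is \'etale locally a toric morphism. Let $E_j$ be the union of the prime divisors contracted by $X\to X_j$.

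The map $\Omega_V/\Gamma_V\to Y$ is \'etale. The pull-back of the tower is an open part of the product of $V$ with the corresponding tower over $V^\perp/\Gamma_V$. The exceptional prime divisors are also products.

\vskip6pt
(ii) {\it A partition of unity.}
Choose $1>L_0\gg L_1\gg\dots\gg L_{n-2}>0$ and write $L_V=L_{\dim V}$, with $L_{\C^n}=0$. Let $\kappa_V$ be smooth on $V^\perp/\Gamma_V$, with values in $[0,1]$, equal to $1$ on $\{\rho_V\le L_V/2\}$ and supported in $\{\rho_V<L_V\}$. Put $\kappa_{\C^n}=1$. Here and below all choices are made $\Gamma$-equivariantly. Let $\chi_V$ be the functions $\kappa_V\prod_{W\subsetneq V}(1-\kappa_W)$, normalized so that $\sum\chi_V^2=1$.

Since $\rho_{V\cap V'}\le C(\rho_V+\rho_{V'})$, the support of $\chi_V$ lies in $\Omega_V$. For the same reason, for each $z$ there is a smallest $W\in\A$ with $\rho_W(z)\le L_W$. Near $z$ only the $\kappa_V$ with $V\supset W$ are nonzero, and the elements outside $\Gamma_W$ move $z$ by a definite amount.

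Consequently, any object built from the $\chi_V$ and from $V$-invariant data agrees, near the points over $z$, with a fixed $W$-invariant object on the product model for $W$. Modulo translations along $W$, these points lie in a compact subset of that model. As $\A$ is finite, \emph{all local bounds for such objects are uniform on $X$}. We use this throughout.

\vskip6pt
(iii) {\it The forms $\eta_j$.}
Write $z=z'+z''\in V\oplus V^\perp$. The function $|z''|^2$ is continuous and strictly plurisubharmonic on $V^\perp/\Gamma_V$. By Richberg's theorem \cite{Ri}, it is approximated within $b^2$ on a neighbourhood of the unit ball by a smooth function $u_V$, with $dd^cu_V$ bounded below by a K\"ahler form independent of $b$. We take $u_{\C^n}=0$. For small $b$, let $\Phi$ be the regularized maximum, with width $b^2$, of the functions
$$|z'|^2+u_V(z'')+b(\chi_V^2-1),$$
each taken on the set $\{\chi_V>0\}$. A term is inactive where $\chi_V$ is small. So $\Phi$ is smooth and strictly plurisubharmonic on $Y$, and equals $|z|^2$ on $\{\rho\ge1\}$. Put $\Phi_0(z)=\delta^2\Phi(z/\delta)$, and replace $\chi_V$ by $\chi_V(z/\delta)$. This gives the assertions on $\Phi_0$ and $\eta_0$.

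Let $\mathcal I$ be an ideal on $Y$ defined by orders of vanishing along exceptional prime divisors of the tower. On $\Omega_V/\Gamma_V$ it has a finite system $g_V$ of generators depending only on $z''$, with $g_{\C^n}=1$. Put
$$\varphi_{\mathcal I}=\log\sum_V\chi_V^2|g_V|^2 .$$
This function vanishes on $\{\rho\ge\delta\}$. The $|g_V|$ are comparable on the overlaps, so Demailly's gluing inequality \cite[Lemma 3.5]{De} gives
\begin{equation}\label{glue}
dd^c\varphi_{\mathcal I}\ge\sum_V\chi_V^2|g_V|^2e^{-\varphi_{\mathcal I}}\,dd^c\log|g_V|^2-C_\delta\eta_0\quad\text{on }X\setminus E.
\end{equation}

Since $Y$ is $\mathbb Q$-factorial, there is an effective exceptional Cartier divisor $D_j$ on $X_j$ such that $-D_j$ is very ample over $Y$. We take $D_0=0$. Let $\mathcal I_j$ be the direct image of $\mathcal O(-D_j)$, and put $\varphi_j=c_\delta\varphi_{\mathcal I_j}$ with $c_\delta>0$ small. Then $\eta_j=\eta_0+dd^c\varphi_j$ extends to a smooth form on $X_j$. By \eqref{glue}, $\eta_j\ge\frac12\eta_0$ and $\eta_n$ is K\"ahler. The image of $E_j$ in $X_j$ has dimension at most $n-2$. Together with (ii), this proves (a), (b) and (e).

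\vskip6pt
(iv) {\it The functions $\theta_j$.}
We claim that each step $X_j\to X_{j-1}$ is of Fano type, in the following sense. For a suitable multiple $m$ of $|\Gamma|$ there are, locally over $X_{j-1}$, holomorphic sections $e_i$ of $-mK_{X_j}$ such that the volume form $(\sum|e_i|^2)^{-1/m}$ is locally integrable. Write $\partial=\partial_1\wedge\dots\wedge\partial_n$ in local coordinates.

For $j<n$, linearize the stabilizer at a point of the centre $\{w=0\}$, $w\in\C^k$. Take $e_i=P_i(w)\partial^{\otimes m}$, where the $P_i$ are invariant homogeneous polynomials of degree $m(k-1)$ with no common zero except $0$. These sections are holomorphic on $Z_j$ and descend to $X_j$. The volume form is comparable to $|w|^{2-2k}$ times Lebesgue measure, which is integrable. Away from the centre take $\partial^{\otimes m}$.

For $j=n$, diagonalize the stabilizer and take $(z_1\cdots z_n)^{m-|\Gamma|}\partial^{\otimes m}$. For large $m$, its order along each toric divisor lies strictly between $0$ and $m$. This proves the claim.

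Choose $l$ so that the direct image of $\mathcal O(-mK_{X_j})$ on $X_{j-1}$, twisted by $-lD_{j-1}$, is globally generated. Let $\mathcal J_j$ be the ideal of functions $g$ on $Y$ for which $g\,\partial^{\otimes m}$, in the coordinates of $\C^n$, is a holomorphic section of $-mK_{X_j}-lD_{j-1}$. Put
$$\theta_j=\tfrac1m\big(\varphi_{\mathcal J_j}-l\,\varphi_{\mathcal I_{j-1}}\big).$$
Then (c) follows from \eqref{glue}.

By global generation, $e^{-\theta_j}\beta^n$ is locally bounded by a multiple of the integrable volume forms above. Thus $e^{-\theta_j}$ is locally integrable, and clearly so is $e^{h_*}$. On a log resolution both functions are comparable to products of powers of coordinates, with exponents independent of $\delta$. Integrability is then a finite set of strict inequalities, so both lie in $L^p_{loc}$ for some $p>1$ independent of $\delta$. This proves (d).

Finally, let $\Lambda_j$ be minus the logarithm of the squared norm of the canonical section of $\mathcal O(E_j)$, for a Hermitian metric patched by the $\chi_V^2$ and scaled so that $\Lambda_j\ge0$. The functions $h_*$ and $\varphi_j$ have logarithmic singularities along $E$. The function $e^{m(h_*+\theta_j)}$ is locally comparable to a sum of squared norms of meromorphic sections of $-mK_X-lD_{j-1}$, whose poles lie in $E_j$. This proves (f) and completes the proof of Proposition \ref{geom}. \qed

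\begin{thebibliography}{CDR}

\bibitem[Ab]{Ab} M. Abreu, K\"ahler geometry of toric varieties and extremal metrics, Internat. J. Math. 9 (1998).

\bibitem[AR]{AR} V. Apostolov and Y. Rollin, ALE scalar-flat K\"ahler metrics on non-compact weighted projective spaces, Math. Ann. 367 (2017).

\bibitem[ALM]{ALM} C. Arezzo, R. Lena and L. Mazzieri, On the resolution of extremal and constant scalar curvature K\"ahler orbifolds, arXiv:1507.04729.

\bibitem[AP]{AP} C. Arezzo and F. Pacard, Blowing up and desingularizing constant scalar curvature K\"ahler manifolds, Acta Math. 196 (2006).

\bibitem[BT]{BT} E. Bedford and B. A. Taylor, A new capacity for plurisubharmonic functions, Acta Math. 149 (1982).

\bibitem[BG]{BG} L. Borisov and P. Gunnells, Wonderful blowups associated to group actions, Selecta Math. 8 (2002).

\bibitem[BJT]{BJT} S. Boucksom, M. Jonsson and A. Trusiani, Weighted extremal K\"ahler metrics on resolutions of singularities, arXiv:2412.06096.

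\bibitem[CS]{CS} D. Calderbank and M. Singer, Einstein metrics and complex singularities, Invent. Math. 156 (2004).

\bibitem[CC]{CC} X. X. Chen and J. Cheng, On the constant scalar curvature K\"ahler metrics (I): a priori estimates, J. Amer. Math. Soc. 34 (2021).

\bibitem[CY]{CY} S. Y. Cheng and S. T. Yau, On the existence of a complete K\"ahler metric on noncompact complex manifolds and the regularity of Fefferman's equation, Comm. Pure Appl. Math. 33 (1980).

\bibitem[CDR]{CDR} R. Conlon, A. Degeratu and F. Rochon, Quasi-asymptotically conical Calabi--Yau manifolds, Geom. Topol. 23 (2019).

\bibitem[DP]{DP} C. De Concini and C. Procesi, Wonderful models of subspace arrangements, Selecta Math. 1 (1995).

\bibitem[De]{De} J.-P. Demailly, Regularization of closed positive currents and intersection theory, J. Algebraic Geom. 1 (1992).

\bibitem[J]{J} D. Joyce, Compact manifolds with special holonomy, Oxford University Press, 2000.

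\bibitem[Ka]{Ka} M. Kanai, Rough isometries, and combinatorial approximations of geometries of noncompact Riemannian manifolds, J. Math. Soc. Japan 37 (1985).

\bibitem[Kol]{Kol} J. Koll\'ar, Lectures on resolution of singularities, Princeton University Press, 2007.

\bibitem[Ko]{Ko} S. Ko\l odziej, The complex Monge-Amp\`ere equation, Acta Math. 180 (1998).

\bibitem[Kr]{Kr} P. Kronheimer, The construction of ALE spaces as hyper-K\"ahler quotients, J. Differential Geom. 29 (1989).

\bibitem[L]{L} C. LeBrun, Counter-examples to the generalized positive action conjecture, Comm. Math. Phys. 118 (1988).

\bibitem[LV]{LV} M. Lock and J. Viaclovsky, A sm\"org\aa sbord of scalar-flat K\"ahler ALE surfaces, J. Reine Angew. Math. 746 (2019).

\bibitem[PP]{PP} H. Pedersen and Y. S. Poon, Hamiltonian constructions of K\"ahler-Einstein metrics and K\"ahler metrics of constant scalar curvature, Comm. Math. Phys. 136 (1991).

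\bibitem[Ri]{Ri} R. Richberg, Stetige streng pseudokonvexe Funktionen, Math. Ann. 175 (1968).

\bibitem[SC]{SC} L. Saloff-Coste, Aspects of Sobolev-type inequalities, Cambridge University Press, 2002.

\bibitem[Sa]{Sa} O. Savin, Small perturbation solutions for elliptic equations, Comm. Partial Differential Equations 32 (2007).

\bibitem[Si]{Si} S. Simanca, K\"ahler metrics of constant scalar curvature on bundles over $\C P_{n-1}$, Math. Ann. 291 (1991).

\bibitem[TW]{TW} N. Trudinger and X.-J. Wang, The affine Plateau problem, J. Amer. Math. Soc. 18 (2005).

\bibitem[W1]{W1} Y. Wang, On the $C^{2,\alpha}$ regularity of the complex Monge-Amp\`ere equations, Math. Res. Lett. 19 (2012).

\bibitem[W2]{W2} Y. Wang, A Liouville theorem for the complex Monge-Amp\`ere equation, arXiv:1303.2403.

\bibitem[Z]{Z} B. Zhou, The first boundary value problem for Abreu's equation, Int. Math. Res. Not. (2012).

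\end{thebibliography}

\end{document}
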